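\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Almost normal matrices over topological spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
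\maketitle

\begin{abstract}
Let $A$ be a square matrix whose entries are continuous complex-valued functions on a paracompact space of dimension $d$. We prove that $A$ lies within $c\sqrt{d+1}\,\|A^*A-AA^*\|^{1/2}$ of a normal matrix of continuous functions, where $c$ is an absolute constant. Thus Lin's theorem on almost commuting matrices holds over every such space. We then use the Sullivan conjecture to show that no estimate is independent of both $d$ and the size of the matrix. It follows that the normal matrix in Lin's theorem cannot be chosen continuously, and we construct a simple unital AH algebra in which the theorem fails. We also give a homotopy classification, up to approximate unitary equivalence, of normal matrices with repeated eigenvalues.
\end{abstract}

\tableofcontents

\section{Introduction}

Normal matrices with complex entries have two fundamental properties. The first is that their eigenvalues classify them up to unitary equivalence. The second, which lies much deeper, is that normality is stable. Answering a question of Rosenthal \cite{Ro} and Halmos \cite{Ha}, H.~Lin \cite{Lin} proved that for every $\varepsilon>0$ there is a $\delta>0$, \emph{independent of the size of the matrix}, such that each matrix $A$ with $\|A\|\le1$ and $\|[A^*,A]\|\le\delta$ is within $\varepsilon$ of a normal matrix. Here $\|\cdot\|$ is the operator norm and $[S,T]=ST-TS$. Equivalently, almost commuting Hermitian matrices are close to commuting ones.

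One would like to know what becomes of these properties when the entries depend on a parameter. For a space $X$, we write $M_n(C(X))$ for the algebra of continuous maps $X\to M_n(\C)$ and call its elements \emph{matrices over $X$}. Such a matrix is normal, Hermitian, or unitary if all of its values are, and its norm is the supremum of the norms of its values. All our spaces are Hausdorff, and dimension means covering dimension.

The first property was examined in this setting by R.~Kadison \cite{Kad} and by K.~Grove and G.~K.~Pedersen \cite{GP}. Later, G.~Friedman and E.~Park \cite{FP,FP2} showed that when no eigenvalue is ever repeated, a twisted cohomology class of degree two decides whether normal matrices with the same characteristic polynomial are unitarily equivalent. They asked what happens when eigenvalues are allowed to collide. Collisions cannot always be perturbed away. For example, consider
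\[
\begin{pmatrix}x_3&x_1-ix_2\\x_1+ix_2&-x_3\end{pmatrix}
\]
over the unit ball of $\R^3$. A nearby normal matrix with distinct eigenvalues would have an eigenline bundle extending the Hopf bundle across the ball. When eigenvalues collide, we can no longer assemble normal matrices from line bundles. The usual substitutes, such as interpolating between nearby normal matrices or patching them with a partition of unity, give matrices that are only almost normal. This brings us to the second property.

\begin{question*}
Is an almost normal matrix over $X$ close to a normal matrix over $X$, with an estimate that does not depend on $n$? In particular, can the normal matrix in Lin's theorem be chosen as a continuous function of $A$?
\end{question*}

Earlier work answers the first part in dimensions zero and one. P.~Friis and M.~R\o rdam \cite{FR} extended Lin's theorem to $C^*$-algebras of stable rank one; for compact $X$, this covers $M_n(C(X))$ exactly when $\dim X\le1$. I.~Kachkovskiy and Y.~Safarov \cite{KS} obtained the optimal estimate, a constant times $\|[A^*,A]\|^{1/2}$, under hypotheses that include real rank zero and cover $\dim X=0$. Both arguments move the spectrum, taken over all of $X$ at once, onto a one-dimensional set. In dimension two this is impossible even for the $1$-by-$1$ matrix $z$ over the unit disk, because every small perturbation of $z$ has a disk in its range. We do not know of an earlier answer for general spaces of dimension two or more.

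We answer both parts of the question. The first answer is positive in every finite dimension (Theorem \ref{T: main}).

\begin{theorem*}
There is an absolute constant $c$ with the following property. If $X$ is paracompact, $\dim X\le d$, and $A\in M_n(C(X))$, then there is a normal $B\in M_n(C(X))$ such that
\[
\|A(x)-B(x)\|\le c\sqrt{d+1}\;\|[A(x)^*,A(x)]\|^{1/2}\qquad\text{for all }x\in X.
\]
\end{theorem*}

No assumption is made on the eigenvalues of $A$ or the cohomology of $X$, and scaling shows that $1/2$ is the only possible exponent. The proof also applies to families of compact perturbations of normal operators, and for those the order of growth $\sqrt{d+1}$ is optimal (Example \ref{E: sharp}).

The second answer is negative (Theorem \ref{T: failure}).

\begin{theorem*}
For every $\delta>0$ there are a closed manifold $X$ and a matrix $A$ over $X$, with $\|A\|=1$ and $\|[A^*,A]\|\le\delta$, such that $\|A-B\|\ge1$ for every normal matrix $B$ over $X$.
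\end{theorem*}

Each value of this $A$ is very close to a normal matrix, yet no normal matrix over $X$ approximates $A$ better than zero does. Consequently, no procedure whose output depends continuously on its input can achieve the conclusion of Lin's theorem (Corollary \ref{C: selection}). The obstruction is a Borsuk--Ulam theorem for special unitary groups in which the relevant Euler class vanishes. We deduce it from H.~Miller's solution of the Sullivan conjecture \cite{Mi}, by way of a theorem of C.~McGibbon \cite{McG}. The obstruction also survives in a simple $C^*$-algebra (Theorem \ref{T: simple}).

\begin{theorem*}
There is a simple unital AH algebra with a unique tracial state that contains elements $a_i$ of norm $1$ such that $\|[a_i^*,a_i]\|\to0$ and each $a_i$ is at distance $1$ from the set of normal elements.
\end{theorem*}

Finally, a more elementary argument addresses unitary equivalence itself. Over any compact space, and with any multiplicities, we identify the approximate unitary equivalence classes of normal matrices with an inverse limit of sets of homotopy classes (Theorem \ref{T: classification}).

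\paragraph{Organization.}
In Section \ref{S: cuts} we construct projections that split an almost commuting pair locally on $X$. In Section \ref{S: approx} we patch these together to prove the first theorem, and in Section \ref{S: equiv} we discuss unitary equivalence. Section \ref{S: shifts} introduces weighted shifts built from vector bundles. In Section \ref{S: large} we review the homotopy theory we need and apply it to these shifts to prove the second theorem. The simple $C^*$-algebra is constructed in Section \ref{S: simple}, and Section \ref{S: questions} lists some problems that remain.

\section{A useful family of projections}\label{S: cuts}

If $A=H+iK$ with $H$ and $K$ Hermitian, then $[A^*,A]=2i[H,K]$, so we may work with Hermitian pairs. We start from the following case of \cite[Theorem 1.1]{KS}.

\begin{theorem}[Kachkovskiy--Safarov]\label{T: KS}
There is a constant $\kappa\ge1$ such that for all $n$ and all Hermitian $H,K\in M_n(\C)$, there are commuting Hermitian matrices $H_0,K_0$ with
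\[
\max\{\|H-H_0\|,\|K-K_0\|\}\le\kappa\,\|[H,K]\|^{1/2}.
\]
\end{theorem}

Write $\chi_S$ for the indicator function of $S\subseteq\R$. Fix a smooth even function $g:\R\to[0,1]$ that is supported in $(-1/4,1/4)$ and equals $1$ near $0$, and set $f=(1-g^2)\chi_{[0,\infty)}$. Both $f'$ and $g'$ are smooth with compact support. We normalize Fourier transforms by $h(t)=\int e^{ist}\wh h(s)\,ds$, and we put
\[
\Lambda=\max\bigl\{1,\|\wh{f'}\|_1,\|\wh{g'}\|_1\bigr\},\qquad \eta=\frac1{100\Lambda},\qquad \gamma=\Bigl(\frac{\eta}{2\kappa}\Bigr)^2.
\]
For $h=f$ or $g$ we have $h(t)=h(0)+\int (is)^{-1}(e^{ist}-1)\wh{h'}(s)\,ds$. Since $\|e^{isH}-e^{isH_0}\|\le|s|\,\|H-H_0\|$ and $\|[e^{isH},K]\|\le|s|\,\|[H,K]\|$, it follows that
\begin{equation}\label{E: lipschitz}
\|h(H)-h(H_0)\|\le\Lambda\|H-H_0\|,\qquad \|[h(H),K]\|\le\Lambda\|[H,K]\|.
\end{equation}

\begin{definition}
Let $H$ and $K$ be Hermitian and let $j\in\Z$. A \emph{cut at $j$} for $(H,K)$ is an orthogonal projection $P$ such that
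\[
\chi_{[j+1/4,\infty)}(H)\le P\le\chi_{(j-1/4,\infty)}(H)\qquad\text{and}\qquad\|[P,K]\|\le2/5.
\]
\end{definition}

The reduction of the almost commuting problem to projections of this kind is due to K.~Davidson \cite{Da}.

\begin{proposition}\label{P: local}
Let $H$ and $K$ be Hermitian matrices over $X$ with $\|[H,K]\|\le\gamma$. Every point of $X$ has an open neighborhood on which there are continuous functions $P_j$, for $j\in\Z$, such that $P_j(x)$ is a cut at $j$ for $(H(x),K(x))$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{T: KS} at the given point. This gives constant commuting matrices $H_0,K_0$ and a neighborhood on which $\|H(x)-H_0\|<\eta$ and $\|K(x)-K_0\|<\eta$. On this neighborhood, define
\[
Q_j=\chi_{[j,\infty)}(H_0),\qquad Z_j=f(H-j)+g(H-j)\,Q_j\,g(H-j).
\]
If $H$ is replaced by $H_0$, the formula for $Z_j$ gives $Q_j$. Hence $\|Z_j-Q_j\|\le3\Lambda\eta<1/4$ by \eqref{E: lipschitz}. The spectrum of the Hermitian matrix $Z_j(x)$ is therefore within $1/4$ of $\{0,1\}$, and
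\[
P_j=\frac1{2\pi i}\int_{|z-1|=1/2}(z-Z_j)^{-1}\,dz
\]
is a continuous projection. The matrix $Z_j$ is the identity on the range of $\chi_{[j+1/4,\infty)}(H)$ and is zero on the range of $\chi_{(-\infty,j-1/4]}(H)$, so the same holds for $P_j$. This is the first condition for a cut.

Because $Q_j$ commutes with $K_0$, we have $\|[Q_j,K]\|\le2\eta$. Thus $\|[Z_j,K]\|\le3\Lambda\gamma+2\eta\le1/20$. The resolvent has norm at most $4$ on the contour, so $\|[P_j,K]\|\le8\|[Z_j,K]\|\le2/5$.
\end{proof}

Two cuts at the same integer may have different ranks, so we cannot hope to interpolate between them. However, cuts at different integers do not interfere with each other, however they were chosen. To see this, we make $K$ banded with respect to $H$, as in \cite{Da,Has}. Set
\[
\wt K=\int e^{isH}Ke^{-isH}\,\wh g(s)\,ds.
\]
This is Hermitian and depends continuously on $(H,K)$. Since $\int\wh g=1$, we have $\|K-\wt K\|\le\Lambda\|[H,K]\|$. In an orthonormal eigenbasis for $H$ with eigenvalues $\lambda_a$, the entries of $\wt K$ are $g(\lambda_a-\lambda_b)K_{ab}$. Therefore
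\begin{equation}\label{E: band}
\chi_S(H)\,\wt K\,\chi_T(H)=0\qquad\text{if }\operatorname{dist}(S,T)\ge1/4.
\end{equation}
Let $\Pi_j=\chi_{(j-1/2,j+1/2)}(H)$, and for a projection $P$ let
\[
R(P)=P\wt K(1-P)+(1-P)\wt KP.
\]

\begin{lemma}\label{L: independent}
Suppose that $\|[H,K]\|\le\gamma$ and that $P$ is a cut at $j$.
\begin{enumerate}
\item $\|R(P)\|\le1/2$ and $R(P)=\Pi_jR(P)\Pi_j$.
\item $P$ commutes with $\wt K-R(P)$, and with $R(P')$ for every cut $P'$ at an integer $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|R(P)\|=\|[P,\wt K]\|\le2/5+2\Lambda\gamma\le1/2$. Let $\Pi_+=\chi_{(j-1/4,\infty)}(H)$ and $\Pi_-=\chi_{(-\infty,j+1/4)}(H)$. Then
\[
P\wt K(1-P)=P\,\Pi_+\wt K\Pi_-\,(1-P).
\]
By \eqref{E: band}, multiplying $\Pi_+\wt K\Pi_-$ by $\Pi_j$ on either side does not change it. Also, $P$ commutes with $\Pi_j$, because $P$ is the sum of $\chi_{[j+1/4,\infty)}(H)$ and a subprojection of $\Pi_j$. This proves the first statement.

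The matrix $\wt K-R(P)=P\wt KP+(1-P)\wt K(1-P)$ commutes with $P$. Finally, $P\Pi_i=\Pi_i$ if $i>j$ and $P\Pi_i=0$ if $i<j$. In both cases $P$ commutes with $R(P')=\Pi_iR(P')\Pi_i$.
\end{proof}

\section{Approximation by normal matrices}\label{S: approx}

We now cover $X$ by $d+1$ open sets that carry cuts, and we allow each set to use only its own residue class of integers modulo $d+1$.

\begin{proposition}\label{P: patch}
Let $X$ be paracompact with $\dim X\le d$, and let $H$ and $K$ be Hermitian matrices over $X$, not necessarily bounded, with $\|[H,K]\|\le\gamma$. Then there are commuting Hermitian matrices $H'$ and $K'$ over $X$ with
\[
\|H-H'\|\le2(d+1)\qquad\text{and}\qquad\|K-K'\|\le1.
\]
\end{proposition}

\begin{proof}
By Ostrand's theorem \cite{Os}, the cover provided by Proposition \ref{P: local} has an open refinement that is the union of $d+1$ families, each consisting of pairwise disjoint sets. Let $O_0,\dots,O_d$ be the unions of these families. Over each $O_l$ there is a continuous cut at every integer. Choose a partition of unity $\phi_0,\dots,\phi_d$ with $\phi_l$ supported in $O_l$. Choose also continuous functions $\psi_l:X\to[0,1]$, supported in $O_l$, with $\psi_l=1$ on the support of $\phi_l$.

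Extend the notation $O_j,\phi_j,\psi_j$ to all $j\in\Z$ with period $d+1$. For each $j$, choose a continuous cut $P_j$ at $j$ over $O_j$, and define
\begin{align*}
H'&=(d+1)\Bigl(\sum_{j>0}\phi_jP_j-\sum_{j\le0}\phi_j(1-P_j)\Bigr),\\
K'&=\wt K-\sum_{j\in\Z}\psi_jR(P_j),
\end{align*}
where the $j$th terms are extended by zero outside $O_j$. Because $H$ is locally bounded, locally we have $P_j=0$ for $j\gg0$ and $P_j=1$ for $j\ll0$. So the sums are locally finite, and $H'$ and $K'$ are continuous and Hermitian.

At a point where $\phi_j\ne0$, we have $\psi_j=1$ and
\[
K'=\bigl(\wt K-R(P_j)\bigr)-\sum_{i\ne j}\psi_iR(P_i).
\]
This commutes with $P_j$ by Lemma \ref{L: independent}. Hence $K'$ commutes with every term of $H'$. The projections $\Pi_j$ are pairwise orthogonal, so the same lemma gives $\|K-K'\|\le\Lambda\gamma+1/2\le1$.

It remains to estimate $H-H'$. Grouping the terms by residue class gives $H'=\sum_{l=0}^d\phi_lH_l$, where over $O_l$
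\[
H_l=(d+1)\Bigl(\sum_{j>0,\ j\equiv l}P_j-\sum_{j\le0,\ j\equiv l}(1-P_j)\Bigr).
\]
Let $s_l(t)$ be the number obtained from this formula on replacing each $P_j$ by $\chi_{[j,\infty)}(t)$. It is $d+1$ times the signed count of integers congruent to $l$ between $0$ and $t$, so $|s_l(t)-t|\le d+1$. The definition of a cut gives
\[
\chi_{[j,\infty)}(H-1/4)\le P_j\le\chi_{[j,\infty)}(H+1/4),
\]
and therefore $s_l(H-1/4)\le H_l\le s_l(H+1/4)$. Thus $\|H-H_l\|\le d+5/4$ on $O_l$, and the same bound holds for the convex combination $H'$.
\end{proof}

\begin{theorem}\label{T: main}
Let $c=3/\sqrt{2\gamma}$. If $X$ is paracompact, $\dim X\le d$, and $A\in M_n(C(X))$, then there is a normal $B\in M_n(C(X))$ such that
\[
\|A(x)-B(x)\|\le c\sqrt{d+1}\;\|[A(x)^*,A(x)]\|^{1/2}\qquad\text{for all }x\in X.
\]
\end{theorem}

\begin{proof}
Write $A=H+iK$ and $\delta(x)=\|[H(x),K(x)]\|$. The open set $X'=\{\delta>0\}$ is a countable union of closed sets, so it is paracompact and has dimension at most $d$. On $X'$, define positive continuous functions
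\[
a=\Bigl(\frac{\delta}{(d+1)\gamma}\Bigr)^{1/2},\qquad b=(d+1)a.
\]
Then $\|[H/a,K/b]\|=\gamma$ at each point of $X'$. Apply Proposition \ref{P: patch} to the pair $(H/a,K/b)$ to get $H'$ and $K'$, and set $B=aH'+ibK'$. This matrix is normal, and at each point of $X'$
\[
\|A-B\|\le2(d+1)a+b=3\sqrt{(d+1)\delta/\gamma},
\]
which is the required bound. Outside $X'$, set $B=A$. The bound shows that $B-A$ is continuous on all of $X$.
\end{proof}

Notice that $B$ agrees with $A$ wherever $A$ is already normal. This gives the following consequence.

\begin{corollary}\label{C: paths}
Let $A$ and $B$ be normal matrices over a paracompact space $X$ with $\dim X\le d$. There is a homotopy $A_t$ of normal matrices from $A$ to $B$ such that
\[
\|A_t(x)-A(x)\|\le\bigl(1+c\sqrt{d+2}\bigr)\|A(x)-B(x)\|
\]
for all $t$ and $x$. Over an arbitrary space, the same holds with the constant $1+cn$.
\end{corollary}

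\begin{proof}
Let $D=B-A$ and $T_t=A+tD$. The commutator $[T_t^*,T_t]$ is quadratic in $t$ and vanishes at $0$ and $1$, so it equals $t(t-1)[D^*,D]$. Its norm at $x$ is thus at most $\|D(x)\|^2/4$. The first claim follows from Theorem \ref{T: main} applied over $X\times[0,1]$. For the second, apply the theorem to the identity map of the space $M_n(\C)$, which has dimension $2n^2$. This gives a continuous map $\Phi$ into the normal matrices with $\|\Phi(T)-T\|\le2cn\|[T^*,T]\|^{1/2}$, and we take $A_t=\Phi(T_t)$.
\end{proof}

\begin{remark}\label{R: bundles}
Proposition \ref{P: local} is local, so Theorem \ref{T: main} holds equally for endomorphisms of a Hermitian vector bundle. Recall that an \emph{AH algebra} is an inductive limit of algebras of such endomorphisms over compact metric spaces. If these spaces all have dimension at most $d$, then by approximation each element $a$ of the limit has distance at most $c\sqrt{d+1}\,\|[a^*,a]\|^{1/2}$ from the normal elements.
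\end{remark}

\begin{remark}\label{R: operators}
Theorem \ref{T: main} also holds for a norm-continuous family of bounded operators on a Hilbert space, provided that each $A(x)$ is a compact perturbation of a normal operator. This hypothesis is preserved when $H$ and $K$ are rescaled. It implies that every $A(x)-z$ is a limit of invertible operators, and under that condition \cite[Theorem 1.1]{KS} again yields Theorem \ref{T: KS}. Equation \eqref{E: band} follows by approximating $H$ with step functions of $H$. The rest of the proof is unchanged.
\end{remark}

\section{Unitary equivalence with repeated eigenvalues}\label{S: equiv}

In this section $X$ is compact. Matrices $A$ and $B$ over $X$ are \emph{approximately unitarily equivalent} if $\inf_U\|UAU^*-B\|=0$, where $U$ runs over the unitary matrices over $X$. Corollary \ref{C: paths} turns approximate equivalences into homotopies that barely move the eigenvalues. The next lemma goes in the other direction, using the standard intertwiner for nearby families of projections.

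\begin{lemma}\label{L: transport}
Let $r>0$, and let $A_t$, $0\le t\le1$, be a path of normal matrices in $M_n(C(X))$. Suppose that every eigenvalue of $A_t(x)$ is within $r$ of an eigenvalue of $A_0(x)$, for all $t$ and $x$. Then $\|UA_0U^*-A_1\|\le6nr$ for some unitary matrix $U$ over $X$.
\end{lemma}

\begin{proof}
Join two eigenvalues of $A_0(x)$ if their distance is at most $s$, and call the resulting components the \emph{$s$-clusters} at $x$. If $s>2r$, the closed $r$-neighborhoods of these clusters are disjoint. Let $P_\Gamma(x,t)$ be the spectral projection of $A_t(x)$ for the neighborhood of the cluster $\Gamma$; these projections sum to the identity.

As $s$ increases, the partition into clusters changes at most $n-1$ times. Choose distinct numbers $s_1,\dots,s_n$ in $(2r,3r)$, and let $O_i$ be the set of $x$ for which it does not change at $s_i$. These sets are open and cover $X$, and the $s_i$-clusters vary continuously on $O_i$. Take a partition of unity $\phi_i$ with supports in the $O_i$, and for $t<t'$ set
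\[
T(x)=\sum_i\phi_i(x)\sum_{s_i\text{-clusters }\Gamma}P_\Gamma(x,t')P_\Gamma(x,t).
\]
Each $3r$-cluster $\Delta$ is a union of $s_i$-clusters, so $T(x)P_\Delta(x,t)=P_\Delta(x,t')T(x)$. By compactness, $\|T-1\|<1$ whenever $t'-t$ is small enough. The unitary $T(T^*T)^{-1/2}$ then satisfies the same relation.

Multiplying these unitaries along a fine subdivision of $[0,1]$ gives a unitary $U$ that conjugates each $P_\Delta(x,0)$ to $P_\Delta(x,1)$. Fix $z\in\Delta$. On the range of $P_\Delta(x,1)$, both $UA_0U^*$ and $A_1$ are normal with eigenvalues within $3nr$ of $z$. Hence they differ there by at most $6nr$.
\end{proof}

Let $\mu\in C(X)[\lambda]$ be monic of degree $n$. Let $\mc N_r(\mu)$ be the space of normal matrices over $X$ whose eigenvalues at each point can be paired with the roots of $\mu$, counting multiplicities, at distances less than $r$. The unitary matrices over $X$ act on the set of path components of $\mc N_r(\mu)$. We denote the set of orbits by $\mc H_r(\mu)$.

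\begin{theorem}\label{T: classification}
For every compact $X$ and every monic $\mu$, the natural map is a bijection from the set of approximate unitary equivalence classes of normal matrices with characteristic polynomial $\mu$ to $\varprojlim_{r\to0}\mc H_r(\mu)$.
\end{theorem}

\begin{proof}
By continuity of eigenvalues, $\mc N_r(\mu)$ is open in the space of normal matrices over $X$. By Corollary \ref{C: paths}, so are its path components. The map is therefore well defined. If $A$ and $B$ have the same class in $\mc H_r(\mu)$, then Lemma \ref{L: transport} gives a conjugate of $A$ within $12nr$ of $B$. So the map is injective.

Given an element of the inverse limit, represent its term in $\mc H_{2^{-k}}(\mu)$ by $A_k$. After conjugating successively, we may assume that $\|A_{k+1}-A_k\|\le12n2^{-k}$. The limit $A$ of this sequence is normal with characteristic polynomial $\mu$. For each $r$, the path component of $A$ in $\mc N_r(\mu)$ contains $A_k$ for all large $k$. Thus $A$ maps to the given element.
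\end{proof}

If $\mu$ has no repeated roots and $r$ is small, the clusters above are single eigenvalues. Approximate equivalence is then the same as unitary equivalence, and we recover the relation studied in \cite{FP}.

\section{Weighted shifts of vector bundles}\label{S: shifts}

A unilateral shift whose weights increase slowly from $0$ to $1$ is almost normal, but its Fredholm index keeps it away from the normal operators \cite{BO}. We adapt this example by joining a shift on one vector bundle to a backward shift on another.

Let $V$ and $W$ be Hermitian vector bundles of the same rank $v\ge1$ over a compact space $X$. Suppose we have a third Hermitian bundle $F$ and a unitary isomorphism $u:V\oplus F\to W\oplus F$. Fix an integer $r\ge1$, take copies $V_i$ of $V$ and $W_i$ of $W$, and let
\[
E=V_1\oplus\dots\oplus V_r\oplus F\oplus W_r\oplus\dots\oplus W_1.
\]
Define an endomorphism $A$ of $E$ as follows. For $1\le i<r$, it maps $V_i$ to $V_{i+1}$ and $W_{i+1}$ to $W_i$ by $\sqrt{i/r}$ times the identity. It is zero on $W_1$. It maps
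\[
D=V_r\oplus F\qquad\text{onto}\qquad D'=W_r\oplus F
\]
by $u$. On $V_i$, $F$, and $W_i$, the endomorphism $A^*A$ is multiplication by $i/r$, $1$, and $(i-1)/r$, while $AA^*$ is multiplication by $(i-1)/r$, $1$, and $i/r$. Therefore
\begin{equation}\label{E: shift}
\|A\|=1\qquad\text{and}\qquad\|[A^*,A]\|=1/r.
\end{equation}
The orthogonal complements
\[
D^\perp=V^{\oplus(r-1)}\oplus W^{\oplus r}\qquad\text{and}\qquad D'^\perp=V^{\oplus r}\oplus W^{\oplus(r-1)}
\]
have rank $m=(2r-1)v$. It is essential that they do not involve $F$.

Fix $0<\rho<1$ and distinct complex numbers $z_0,\dots,z_m$ of modulus less than $1-\rho$. Let $\mc T_\rho$ be the space of pairs $(x,T)$ with $T\in\End(E_x)$ and $\|T-A(x)\|\le\rho$. For such a pair, write
\[
T-z_j=\begin{pmatrix}T_{11}&T_{12}\\T_{21}&T_{22}\end{pmatrix}:D_x\oplus D_x^\perp\longrightarrow D'_x\oplus D_x'^\perp.
\]
Since $\|T_{11}-u(x)\|<1$, the block $T_{11}$ is invertible. So the Schur complement
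\[
S_j(x,T)=T_{22}-T_{21}T_{11}^{-1}T_{12}\in\Hom(D_x^\perp,D_x'^\perp)
\]
is defined and continuous on $\mc T_\rho$.

\begin{lemma}\label{L: schur}
If $(x,T)\in\mc T_\rho$ and $T$ is normal, then at least one of the maps $S_0(x,T),\dots,S_m(x,T)$ is invertible.
\end{lemma}

\begin{proof}
If $S_j(x,T)w=0$ with $w\ne0$, then $(-T_{11}^{-1}T_{12}w,w)$ is an eigenvector of $T$ for $z_j$. Suppose this happens for every $j$. As $T$ is normal, these $m+1$ eigenvectors are orthogonal, so $\|T\xi\|<1-\rho$ for each unit vector $\xi$ in their span. But $D_x$ has codimension $m$, so it contains such a vector $\xi$. Then $\|A(x)\xi\|=1$, contradicting $\|T-A(x)\|\le\rho$.
\end{proof}

\begin{example}\label{E: sharp}
Nothing above requires $F$ to have finite rank. Let $X=\C P^{2r}$, which has dimension $d=4r$. Let $V$ be the tautological line bundle, let $W$ be the trivial line bundle, and let $F$ be the Hilbert space sum $\bigoplus_{i>r}(V_i\oplus W_i)$. Define $u$ by sending $V_i$ to $V_{i+1}$ and $W_{i+1}$ to $W_i$ for $i\ge r$. The Hilbert bundle $E$ is trivial by Kuiper's theorem. So $A$ is a norm-continuous family of operators, each of which is a finite rank perturbation of a bilateral shift.

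Suppose that $B$ is a normal family with $\|A-B\|\le\rho<1$. By Lemma \ref{L: schur}, the $2r$ determinants $\det S_j(x,B(x))$ have no common zero. They are sections of $\Hom(\det D^\perp,\det D'^\perp)\cong V$, and this contradicts $c_1(V)^{2r}\ne0$. Hence every normal family $B$ satisfies
\[
\|A-B\|\ge1=\tfrac12\sqrt d\;\|[A^*,A]\|^{1/2}.
\]
The estimate of Remark \ref{R: operators} is therefore sharp up to the absolute constant.
\end{example}

\section{Spaces of large dimension}\label{S: large}

To obtain matrices, we need $F$ to have finite rank. Then $V$ and $W$ are stably isomorphic and have the same Chern classes, so the argument of Example \ref{E: sharp} breaks down. We need another way to force sections to vanish.

\subsection{Background from homotopy theory}

Let $G$ be a finite group, and let $\alpha$ be a unitary representation of $G$ of finite dimension at least $2$. Write $S(\alpha)$ for its unit sphere and $\wh S(\alpha)$ for the Bousfield--Kan $2$-completion \cite{BK} of that sphere. Whenever a completion appears, we replace spaces by their singular complexes. Completion is a functor, so $G$ acts on $\wh S(\alpha)$ and there is a $G$-map $S(\alpha)\to\wh S(\alpha)$. Let $\sigma$ denote the sign representation of $\Z/2$ on $\C$, and give $S^M$ and $S^\infty$ the antipodal action.

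We will use two published theorems. The first is McGibbon's consequence \cite{McG} of Miller's theorem \cite{Mi}. The second is the generalized Sullivan conjecture, proved by Carlsson \cite{Ca}, Lannes \cite{La}, and Miller.

\begin{theorem}\label{T: McG}
Let $Z$ be a connected infinite loop space with torsion fundamental group, and let $Y$ be the $2$-completion of a simply connected finite complex. Then the space of based maps $Z\to Y$ is weakly contractible.
\end{theorem}

\begin{theorem}\label{T: Sullivan}
Let $Y$ be a finite $\Z/2$-CW complex with $2$-completion $\wh Y$. The natural map from the $2$-completion of the fixed set $Y^{\Z/2}$ to the space of equivariant maps $\Map(S^\infty,\wh Y)^{\Z/2}$ is a weak equivalence.
\end{theorem}

We also use a standard fact about free actions. If $G$ acts freely on $Z$, and a $G$-map of Kan complexes $Y\to Y'$ is a weak equivalence, then every $G$-map $Z\to Y'$ lifts to $Y$ up to $G$-homotopy.

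\begin{definition}
A free $G$-space $Z$ is \emph{$\alpha$-essential} if there is no $G$-map $Z\to\wh S(\alpha)$.
\end{definition}

In that case there is no $G$-map $Z\to S(\alpha)$, so every section of the vector bundle $Z\times_G\alpha$ over $Z/G$ has a zero. The advantage of the completion is the following form of Sullivan's compactness principle.

\begin{lemma}\label{L: compact}
Let $Z$ be the union of an increasing sequence of closed smooth manifolds $Z_q$ with compatible free smooth $G$-actions. If $Z$ is $\alpha$-essential, then so is $Z_q$ for all large $q$.
\end{lemma}

\begin{proof}
The completion $\wh S(\alpha)$ is the limit of a functorial tower of fibrations $Y_s$, and each $Y_s$ has finite homotopy groups \cite[Chapter I]{BK}. Since $Z_q/G$ is a finite complex, induction over its cells shows that $\Map(Z_q,Y_s)^G$ has finitely many components and finite homotopy groups. The $\lim^1$ term in the Milnor sequence \cite[IX.3.1]{BK} therefore vanishes, and
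\[
\pi_0\Map(Z_q,\wh S(\alpha))^G=\varprojlim_s\pi_0\Map(Z_q,Y_s)^G.
\]
These sets are thus compact Hausdorff spaces, and the restriction maps between them are continuous. If all are nonempty, so is their inverse limit over $q$. The homotopy extension property then turns a compatible sequence of homotopy classes into a $G$-map $Z\to\wh S(\alpha)$, contrary to hypothesis. So one of the sets is empty, and hence so are all later ones.
\end{proof}

Let $\Z/2$ act freely on $SU(q)$, for $q\ge2$, by left multiplication by
\[
\tau=\operatorname{diag}(-1,-1,1,\dots,1).
\]
Here is the Borsuk--Ulam theorem that we need.

\begin{proposition}\label{P: BU}
For each $k\ge2$, the space $SU(q)$ is $k\sigma$-essential for all large $q$.
\end{proposition}

\begin{proof}
By Lemma \ref{L: compact}, it is enough to treat $SU=\bigcup_qSU(q)$. We use the argument of Zabrodsky's lemma (see \cite{Mi}). The space $SU$ is simply connected, and it is an infinite loop space by Bott periodicity. By Theorem \ref{T: McG}, the inclusion of the constant maps
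\[
\wh S(k\sigma)\longrightarrow\Map(SU,\wh S(k\sigma))
\]
is a weak equivalence. It is equivariant for the conjugation action on the target. An equivariant map $SU\to\wh S(k\sigma)$ would be a fixed point of the target, and so would define a constant equivariant map from $S^\infty$ to the target. Lifting it would give an equivariant map $S^\infty\to\wh S(k\sigma)$. But $S(k\sigma)$ has no fixed points, so this contradicts Theorem \ref{T: Sullivan}.
\end{proof}

The next result will be needed only in Section \ref{S: simple}.

\begin{proposition}\label{P: product}
Let $Z$ be a closed smooth free $G$-manifold that is $\alpha$-essential, and let $\beta$ be a finite-dimensional unitary representation of $G$. Then for all large $M$, the $(G\times\Z/2)$-space $Z\times S^M$ is essential for $\alpha'=\alpha\oplus(\beta\otimes\sigma)$.
\end{proposition}

\begin{proof}
Again it suffices to treat $M=\infty$. An equivariant map $Z\times S^\infty\to\wh S(\alpha')$ is the same as a $G$-map $Z\to\Map(S^\infty,\wh S(\alpha'))^{\Z/2}$. The fixed set of $\Z/2$ in $S(\alpha')$ is $S(\alpha)$. By Theorem \ref{T: Sullivan}, the natural $G$-map from $\wh S(\alpha)$ to this mapping space is a weak equivalence. Lifting would give a $G$-map $Z\to\wh S(\alpha)$, and there is none.
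\end{proof}

\subsection{Application to matrices}

Let $Y_q=SU(q)/(\Z/2)$, and let $L$ be the line bundle over $Y_q$ associated to $\sigma$. Write $\epsilon^k$ for the trivial bundle of rank $k$. The columns of a matrix in $SU(q)$ are equivariant maps from $SU(q)$ to $\C^q$, on which $\Z/2$ acts by $\tau$. They form an orthonormal frame for $2L\oplus\epsilon^{q-2}$, so we have a unitary isomorphism
\[
u:2L\oplus\epsilon^{q-2}\longrightarrow\epsilon^2\oplus\epsilon^{q-2}.
\]
In particular $c_1(L)^2=0$, so Proposition \ref{P: BU} is not detected by the Euler class of $kL$.

Apply the construction of Section \ref{S: shifts} with $V=2L$, $W=\epsilon^2$, and $F=\epsilon^{q-2}$. Using $u$ once for each copy of $V$, we obtain a unitary trivialization of $E$. The endomorphism $A$ thus becomes a matrix
\[
A_{r,q}\in M_n(C(Y_q)),\qquad n=q+4r-2.
\]
Here $m=4r-2$. For $(y,T)\in\mc T_\rho$, consider the block of $S_j(y,T)$ that maps $W^{\oplus r}$ to $V^{\oplus r}$. It lies in the fiber of $\Hom(W^{\oplus r},V^{\oplus r})=4r^2L$. Collecting these blocks for $0\le j\le m$, we get a continuous function
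\[
s_\rho(y,T)\in k_rL_y,\qquad k_r=4r^2(4r-1).
\]
The integer $k_r$ does not depend on $q$ or $\rho$.

\begin{lemma}\label{L: section}
If $(y,T)\in\mc T_\rho$ and $T$ is normal, then $s_\rho(y,T)\ne0$.
\end{lemma}

\begin{proof}
Otherwise every $S_j(y,T)$ maps $W_y^{\oplus r}$ into $W_y^{\oplus(r-1)}$, and so none of them is injective. This contradicts Lemma \ref{L: schur}.
\end{proof}

The second theorem of the introduction is the case $p=1$ of the following.

\begin{theorem}\label{T: failure}
Let $r$ and $p$ be positive integers. The matrix $A=A_{r,q}$ satisfies $\|A\|=1$ and $\|[A^*,A]\|=1/r$. If $q$ is sufficiently large, then there do not exist open sets $O_1,\dots,O_p$ covering $Y_q$ and normal matrices $B_l$ over $O_l$ such that $\|A(y)-B_l(y)\|<1$ for all $l$ and all $y\in O_l$.
\end{theorem}

\begin{proof}
The first statement is \eqref{E: shift}. By Proposition \ref{P: BU}, if $q$ is large then every section of $pk_rL$ has a zero. Suppose that the sets $O_l$ and matrices $B_l$ exist, and take a partition of unity $\phi_l$ with supports in the $O_l$. These supports are compact, so there is a $\rho<1$ with $\|A(y)-B_l(y)\|\le\rho$ on the support of $\phi_l$ for every $l$. By Lemma \ref{L: section}, the formula
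\[
y\longmapsto\bigl(\phi_l(y)\,s_\rho(y,B_l(y))\bigr)_{l=1}^p
\]
defines a section of $pk_rL$ with no zero. This is a contradiction.
\end{proof}

\begin{corollary}\label{C: selection}
Fix $\delta>0$. For all large $n$, every continuous map from
\[
\{T\in M_n(\C):\|T\|\le1,\ \|[T^*,T]\|\le\delta\}
\]
to the normal matrices moves some $T$ a distance at least $1$. Moreover, suppose this set is covered by relatively open sets, each carrying a continuous map to the normal matrices that moves every point by less than $1$. The least number of sets in such a cover tends to infinity with $n$.
\end{corollary}

\begin{proof}
Choose $r\ge1/\delta$, put $q=n-4r+2$, and pull back along $A_{r,q}$.
\end{proof}

\begin{example}\label{E: cube}
Lin's theorem fails over the Hilbert cube, although this space is contractible. For each $r$, take $q$ as in Theorem \ref{T: failure}, embed $Y_q$ in the cube, and extend $A_{r,q}$ to a matrix of norm $1$. Multiply the extension by a function with values in $[0,1]$ that equals $1$ on $Y_q$ and is supported where the self-commutator has norm less than $2/r$. The result has self-commutator of norm at most $2/r$, and it is at distance $1$ from the normal matrices over the cube.
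\end{example}

\section{A simple $C^*$-algebra}\label{S: simple}

We now place a sequence of these matrices in a single simple algebra. The inductive system follows the pattern of J.~Villadsen \cite{Vi}, in which point evaluations are twisted by line bundles. That pattern was recently used by Elliott, Li, and Niu \cite{ELN} to produce a simple algebra that is not singly generated. Villadsen preserves his obstruction from stage to stage by multiplying Euler classes. Our Euler class is zero, and Proposition \ref{P: product} takes the place of that argument.

\begin{theorem}\label{T: simple}
There is a simple unital AH algebra $\mc A$ with a unique tracial state, and there are elements $a_1,a_2,\ldots$ of $\mc A$, such that $\|a_i\|=1$, $\|[a_i^*,a_i]\|=1/i$, and $\|a_i-b\|\ge1$ for every normal $b\in\mc A$.
\end{theorem}

\begin{proof}
We first choose the ranks. Set $n_0=1$. For $i\ge1$, use Proposition \ref{P: BU} to choose $q_i$ so that $SU(q_i)$ is $k_i\sigma$-essential and $n_i=q_i+4i-2$ is a multiple of $n_0+\dots+n_{i-1}$. Write $L_i$ for the line bundle $L$ over $Y_{q_i}$, and let $A_i=A_{i,q_i}$.

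For integers $M_1,M_2,\ldots$ still to be chosen, put
\[
X_j=\prod_{l=1}^j\bigl(Y_{q_l}\times\R P^{M_l}\bigr),\qquad F_l=\C^{n_l}\otimes\zeta_l,\qquad E_j=\bigoplus_{l=0}^jF_l.
\]
Here $X_0$ is a point, $\zeta_0$ is a trivial line bundle, and for $l\ge1$ the bundle $\zeta_l$ is the complexified tautological line bundle of $\R P^{M_l}$. We omit pullbacks from the notation. For $1\le i\le j$, let
\[
\xi_{i,j}=k_iL_i\oplus2\Hom(F_i,E_j\ominus F_i).
\]
We claim that the $M_j$ can be chosen so that every section of every $\xi_{i,j}$ over $X_j$ has a zero.

To see this, fix all the other coordinates and restrict to the subspace
\[
Y_{q_i}\times\R P^{M_i}\times\dots\times\R P^{M_j}.
\]
This is the quotient of $Z_{i,j}=SU(q_i)\times S^{M_i}\times\dots\times S^{M_j}$ by a product of copies of $\Z/2$. The bundles $\zeta_l$ with $l<i$ are trivial on it, and $\xi_{i,j}$ is associated to a representation $\alpha_{i,j}$. Set $Z_{i,i-1}=SU(q_i)$ and $\alpha_{i,i-1}=k_i\sigma$. Then for each $j\ge i$,
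\[
Z_{i,j}=Z_{i,j-1}\times S^{M_j}\qquad\text{and}\qquad\alpha_{i,j}=\alpha_{i,j-1}\oplus(\beta_{i,j}\otimes\sigma),
\]
where $\sigma$ belongs to the last copy of $\Z/2$ and $\beta_{i,j}$ is a representation of the others. Indeed, the new summand is a multiple of $\zeta_i$ if $j=i$, and a multiple of $\zeta_i\otimes\zeta_j$ if $j>i$. Inductively, Proposition \ref{P: product} lets us choose $M_j$ so that $Z_{i,j}$ is $\alpha_{i,j}$-essential for each of the finitely many $i\le j$. This proves the claim.

Next we define the algebra. Choose points $x_j\in X_j$ so that for each $i$, the images in $X_i$ of the $x_j$ with $j\ge i$ are dense. Let $\mc A_j$ be the algebra of endomorphisms of $E_j$. By our choice of $n_j$, there is a unital $*$-homomorphism $\pi_j$ from the endomorphisms of the fiber of $E_{j-1}$ at $x_{j-1}$ to $M_{n_j}(\C)$. Embed $\mc A_{j-1}$ in $\mc A_j$ by
\[
a\longmapsto a\oplus\bigl(\pi_j(a(x_{j-1}))\otimes1_{\zeta_j}\bigr),
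\]
and let $\mc A$ be the inductive limit.

A nonzero element of $\mc A_i$ is nonzero at $x_j$ for some $j\ge i$. Its image in $\mc A_{j+1}$ then vanishes nowhere, and so generates $\mc A_{j+1}$ as an ideal. Hence $\mc A$ is simple. For $a\in\mc A_i$, the normalized trace of the image of $a$ is a function on $X_j$ that differs from a constant by at most $\|a\|\rank E_i/\rank E_j$. This tends to zero, and the tracial states of $\mc A_j$ are given by integrating that function against probability measures. So $\mc A$ has exactly one tracial state.

Let $a_i\in\mc A_i$ act as $A_i\otimes1_{\zeta_i}$ on $F_i$ and as zero on $E_{i-1}$. By \eqref{E: shift}, $\|a_i\|=1$ and $\|[a_i^*,a_i]\|=1/i$. Suppose that $b\in\mc A$ is normal and $\|a_i-b\|<\rho<1$. Form $\mc T_\rho$ and $s_\rho$ for the matrix $A_i$. The zero set of $s_\rho$ is compact, so by Lemma \ref{L: section} there is a $\theta>0$ such that
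\begin{equation}\label{E: theta}
s_\rho(y,T)=0\quad\Longrightarrow\quad\|[T^*,T]\|>\theta.
\end{equation}
Approximate $b$ by an element $b'\in\mc A_j$, with $j\ge i$, so that $\|a_i-b'\|\le\rho$ and $\|[b'^*,b']\|\le\theta$.

Let $e\in\mc A_j$ be the projection onto $F_i$. For $x\in X_j$, let $y$ be its coordinate in $Y_{q_i}$, and let $T(x)$ be the compression of $b'(x)$ to $F_i$. Since $\zeta_i$ is a line bundle, we can regard $T(x)$ as an element of $M_{n_i}(\C)$. The compression of $a_i$ is $A_i(y)$, so $(y,T(x))\in\mc T_\rho$. Therefore
\[
x\longmapsto\Bigl(s_\rho(y,T(x)),\ \bigl((1-e)b'e\bigr)(x),\ \bigl((1-e)b'^*e\bigr)(x)\Bigr)
\]
is a section of $\xi_{i,j}$, and it vanishes at some $x$. At that point $b'(x)$ commutes with $e(x)$. Thus $T(x)$ is a direct summand of $b'(x)$, and $\|[T(x)^*,T(x)]\|\le\theta$. But also $s_\rho(y,T(x))=0$, which contradicts \eqref{E: theta}.
\end{proof}

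\section{Further questions}\label{S: questions}

Several problems remain.

\begin{itemize}
\item Let $c_d$ be the best constant that can replace $c\sqrt{d+1}$ in Theorem \ref{T: main}, for matrices of all finite sizes. We have proved that $c_d=O(\sqrt d)$ and that $c_d\to\infty$. Lemma \ref{L: compact} gives no rate, however, and Example \ref{E: sharp} uses infinite matrices. Does $c_d$ grow like $\sqrt d$? An effective form of Proposition \ref{P: BU} would give an explicit lower bound.

\item Over which infinite-dimensional compact spaces does Lin's theorem hold? The argument of Example \ref{E: cube} excludes every space that contains cubes of all dimensions.

\item The proof of Proposition \ref{P: patch} uses a central partition of unity. Does Lin's theorem hold in every $C^*$-algebra of finite decomposition rank, where the available partitions of unity are only approximately central?

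\item The first constant in Corollary \ref{C: paths} is independent of $n$, but the one in Lemma \ref{L: transport} is not. Suppose that at each point the eigenvalues can be followed through the homotopy along paths of diameter at most $r$. Can $6n$ then be replaced by a function of $\dim X$?
\end{itemize}

\end{document}
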